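# Gauss's count in several variables: minimal cubature and the maximal Waring rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** A cubature node in $d$ variables carries $d+1$ parameters, so one hopes to integrate a $D$-dimensional polynomial space exactly with $D/(d+1)$ nodes. We prove that for $d\ge3$ this count is attained asymptotically, with real weights, by every measure. It follows that the maximal Waring rank of real or complex forms of degree at least three in at least four variables is asymptotic to the generic rank. The previous bound was twice the generic rank. For smooth weight functions we attain the count with positive weights on the square and for symmetric polynomials in every dimension. On the 2-sphere we lower the best known asymptotic bound for positive rules of degree $k$ from $0.40625\,k^2$ to $0.3632\,k^2$ nodes.

## 1. Introduction

Let $\mathbb F$ be $\mathbb R$ or $\mathbb C$. Let $\Pi_k^d$ be the space of polynomials of degree at most $k$ on $\mathbb F^d$, and put $D=\binom{d+k}{d}$. A *rule* with $N$ nodes is a functional $\sum_{j=1}^N w_j\delta_{x_j}$. It depends on $(d+1)N$ parameters, so a generic functional on $\Pi^d_k$ needs at least $D/(d+1)$ nodes. We call this number *Gauss's count*.

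For $d=1$, Gauss quadrature attains this count for every positive measure. The multivariate Gaussian rules of Berens, Schmid and Xu [BSX] and of van Diejen and Emsiz [vDE] use even fewer nodes, but they exist only for very special measures. We ask how many nodes an arbitrary measure needs.

Let $R(d,k)$ be the least $N$ such that every linear functional on $\Pi_k^d$ is a rule with $N$ nodes. Applying a functional to $(t_0+t_1x_1+\dots+t_dx_d)^k$ identifies functionals with forms of degree $k$ in $d+1$ variables. Point evaluations become $k$-th powers of linear forms. Let $r_{\max}(n,k)$ be the least $N$ such that every form of degree $k$ in $n$ variables is a linear combination of $N$ such powers. Then
$$D/(d+1)\le r_{\max}(d+1,k)\le R(d,k).\tag{1}$$
Determining $r_{\max}$ is the Waring problem for forms.

### Previous results

- Alexander and Hirschowitz [AH] proved that a *generic* complex form of degree $k\ge3$ has rank $\lceil D/(d+1)\rceil$, with four exceptions.
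- Blekherman and Teitler [BT] proved that $r_{\max}$ is at most twice the generic complex rank, over both fields. Over $\mathbb C$ this was lowered by one or two in [BHMT].
- De Paris [DP] proved $r_{\max}(3,k)=k^2/4+O(k)$ over $\mathbb C$. He suggested that $r_{\max}(n,k)=c_nk^{n-1}+O(k^{n-2})$ for every $n$. The known bounds gave only $1/n!\le c_n\le 2/n!$.
- Buczyński and Michałek [BM] recently proved that maximal and generic rank agree asymptotically for non-symmetric three-way tensors of growing size.

### New results

Put $\kappa_1=1$, $\kappa_2=1/2$, and $\kappa_d=1/(d+1)$ for $d\ge3$. The first two theorems hold over both fields.

**Theorem 1.** *For fixed $d$, both $R(d,k)$ and $r_{\max}(d+1,k)$ equal $\kappa_dD+O(k^{d-1})$. In particular,*
$$r_{\max}(n,k)=\frac{k^{n-1}}{n!}+O(k^{n-2})\qquad(n\ge4).$$
*The nodes can be taken in any prescribed nonempty open set.*

*More generally, let $X$ be an irreducible affine variety of dimension $d\ge3$ with a smooth $\mathbb F$-point, and let $E_k$ consist of the polynomials of degree at most $k$ restricted to $X$. The least number of nodes in $X(\mathbb F)$ that suffices for every functional on $E_k$ is $\dim E_k/(d+1)+O(k^{d-1})$.*

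**Theorem 2.** *As $d+k\to\infty$ in any manner with $d,k\ge3$, both $R(d,k)$ and $r_{\max}(d+1,k)$ equal $(1+o(1))D/(d+1)$.*

For example, the maximal rank of cubics in $n$ variables is $(1/6+o(1))n^2$.

These theorems cannot hold with positive weights for all positive measures, because measures supported on grids give counterexamples [dDK]. For positive rules we therefore assume some regularity. Call a weight function on a domain *admissible* if it is integrable, smooth in the interior, and bounded below by a positive constant times a power of the distance to the boundary. On the sphere this means smooth and positive. Put
$$\rho_*=\frac6\pi\arcsin\frac1{\sqrt{28}}=0.36311\ldots$$

**Theorem 3.** *In each of the following cases, with $d\ge2$ fixed, every admissible weight has a rule that is exact on $E_k$, has positive weights and nodes in the domain, and has at most $(\rho+o(1))\dim E_k$ nodes as $k\to\infty$.*

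| Domain | $E_k$ | $\rho$ |
|---|---|---|
| square | total degree $\le k$ | $1/3$ |
| $[-1,1]^d$ | degree $\le k$ in each variable | $1/(d+1)$ |
| $1\ge x_1\ge\dots\ge x_d\ge-1$ | symmetric, degree $\le k$ in each variable | $1/(d+1)$ |
| sphere $S^2$, disc, triangle | total degree $\le k$ | $\rho_*$ |

The first three constants are sharp. Rules with fewer nodes than Gauss's count form a nowhere dense subset of $E_k^*$, and the map from smooth weights to their moments is continuous and open. By Baire's theorem, a generic smooth positive weight therefore needs at least Gauss's count for every $k$. An analytic multiple of the Chebyshev weight with the asymptotic lower bound $1/3$ on the square appears in [H].

The third row is the setting of [vDE], whose rules require a density $\prod_i w(x_i)\prod_{i<j}(x_i-x_j)^2$. Theorem 3 needs no such structure and covers, for instance, all Jacobi $\beta$-ensembles.

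For general weights, the earlier constants known to me are Tchakaloff's $1$ [T] and, in the plane with unrestricted nodes, $3/4$ [RS]. For Lebesgue measure on the square or triangle, product Gauss rules give $1/2$. For surface measure on $S^2$, the best previous constant was $13/32=0.40625$, due to Cheng and Yu [CY].

### Method

Theorems 1 and 2 follow from efficient representations of the *zero* functional. For Theorem 1 we obtain these from two interlaced tilings of $\mathbb Z^3$ by $2\times2\times2$ cubes (§3). For Theorem 2 we also use the difference of two consecutive Gaussian rules (§4). Theorem 3 follows by transplanting periodic positive rules that are stable under perturbation (§§5–6).

## 2. Regular rules

Let $E$ be a finite-dimensional space of analytic functions on a $d$-dimensional manifold. Consider the map
$$\Phi:(w_j,x_j)_{j\le N}\longmapsto\sum_jw_j\delta_{x_j}\in E^*.$$
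Zero weights and repeated nodes are allowed. A rule is *null* if $\Phi=0$ there, and *regular* if $d\Phi$ is onto there. When all weights are nonzero, regularity means that no nonzero $f\in E$ has a *double zero* ($f=0$ and $\nabla f=0$) at every node.

Let $Z(E)$ be the least number of nodes in a regular null rule. The following criterion is from [BM].

**Lemma 1.** *Every functional on $E$ is a rule with $Z(E)$ nodes.*

*Proof.* The image of $\Phi$ contains a neighbourhood of $0$ and is closed under scalar multiplication. ∎

We also use that a regular zero of a map persists under $C^1$-small perturbations of the map.

The next lemma is due to Taveira Blomenhofer and Casarotti [BC], following Ådlandsvik and Nenashev. We include a proof that covers both fields.

**Lemma 2.** *Let a product $G$ of general linear groups act rationally and irreducibly on $V$, and let $T\subset V$ be a subspace of dimension $t\ge1$. For generic $g_i\in G$, the sum $S_j=g_1T+\dots+g_jT$ is direct when $j\le\dim V/t-t$. It equals $V$ for some $j\le \dim V/t+t$.*

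*Proof.* Let $a_j$ be the generic dimension of $T\cap S_j$. This sequence is nondecreasing, and $\dim S_{j+1}-\dim S_j=t-a_j$.

Suppose $a_j=a_{j+1}>0$. Then generically $T\cap S_j=T\cap S_{j+1}$. The right side is symmetric in $g_1,\dots,g_{j+1}$, so $T\cap S_j$ does not change when one $g_i$ is replaced by a new generic element. Replacing them one at a time shows that $T\cap S_j$ is a fixed space $W\neq0$. A generic $S_j$ thus contains $W$, and hence contains $gW$ for each fixed $g$. Finitely many spaces $gW$ span $V$, so $S_j=V$.

Consequently the dimension first grows in steps of $t$, and then reaches $\dim V$ in at most $t-1$ further steps. Both claims follow. ∎

## 3. Proof of Theorem 1

### 3.1 A periodic model

Put $s=\min(d,3)$, $e=d-s$, $M=(d+1)^3$ and $Q=\{0,\dots,M-1\}^e$. A *cell* is a set
$$P=(a+\{0,1\}^s)\times(Mb+Q),\qquad a\in\mathbb Z^s,\ b\in\mathbb Z^e.$$
The cells with $a\in2\mathbb Z^s$ are called *tiles*. They partition $\mathbb Z^d$.

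A *model node* is a triple $(P,w,z)$, where $P$ is a cell, $w\in\mathbb F$ and $z\in(\mathbb F^\times)^d$. Its *value* is the function $\alpha\mapsto wz^\alpha1_P(\alpha)$ on $\mathbb Z^d$. The derivatives of the value with respect to $(w,z)$ have the same span as the $d+1$ *columns*
$$z^\alpha1_P(\alpha),\qquad w\,\alpha_iz^\alpha1_P(\alpha)\quad(1\le i\le d).$$

**Lemma 3.** *To each tile $B$ one can attach $\kappa_d|B|$ model nodes, with cells among the translates $B+(\sigma,0)$ for $\sigma\in\{0,1\}^s$, such that:*

1. *the values of all the nodes sum to zero on $\mathbb Z^d$;*
2. *the columns of the nodes attached to any $p$ tiles span a space of dimension at least $p|B|$.*

*Proof.* Identify finitely supported functions on $\mathbb Z^s$ with Laurent polynomials in $t_1,\dots,t_s$. Put $\mathbb K=\mathbb F(t_1^2,\dots,t_s^2)$. Translation by $2\mathbb Z^s$ is multiplication by a monomial in $\mathbb K$. So if some Laurent polynomials are independent over $\mathbb K$, then all their translates by $2\mathbb Z^s$ are independent over $\mathbb F$.

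In one variable, each of the pairs
$$\{1+t,\ t+t^2\},\qquad\{1+t,\ t\},\qquad\{t+t^2,\ t+2t^2\}$$
is a basis of $\mathbb F(t)$ over $\mathbb F(t^2)$. The first pair shows that
$$A_\sigma=t^\sigma\prod_i(1+t_i),\qquad\sigma\in\{0,1\}^s,$$
is a $\mathbb K$-basis of $\mathbb F(t_1,\dots,t_s)$. The other two pairs are the columns at $w=z=1$ of the intervals $\{0,1\}$ and $\{1,2\}$. Taking tensor products gives:

$(*)$ The $s+1$ columns at $z=(1,\dots,1)$ of the cube $\sigma+\{0,1\}^s$ span, over $\mathbb K$, the same space as those $A_{\sigma'}$ for which $\sigma'$ differs from $\sigma$ in at most one place.

Write $\bar\sigma=(1,\dots,1)-\sigma$. Since $s\le3$, every $\sigma'$ differs from either $\sigma$ or $\bar\sigma$ in at most one place. So the columns of the two cubes at $\sigma$ and $\bar\sigma$ together span all the $A_{\sigma'}$.

*The case $d\le3$.* Attach to $B$ two nodes with $z=(1,\dots,1)$. One has cell $B$ and weight $1$. The other has cell $B+(1,\dots,1)$ and weight $-1$. Each of the two families of cells partitions $\mathbb Z^d$, which gives (1). The columns attached to one tile have rank $2^d=|B|$ over $\mathbb K$, which gives (2).

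*The case $d>3$.* The set $\{0,1\}^3$ consists of four pairs $c=\{\sigma,\bar\sigma\}$. Put $J=M^e/(d+1)$, and choose generic points $\zeta_{c,j}\in(\mathbb F^\times)^e$ for each pair $c$ and $1\le j\le J$. Attach to $B$ the $8J=\kappa_d|B|$ nodes
$$\big(B+(\sigma,0),\ (-1)^{\sigma_1},\ (1,1,1,\zeta_{c,j})\big),\qquad\sigma\in c.$$
For fixed $(c,j)$, the sums over all tiles for $\sigma$ and for $\bar\sigma$ cancel. This gives (1).

Let $v(\zeta)=(\zeta^\beta)_{\beta\in Q}$, and let $T(\zeta)\subset\mathbb F^Q$ be the $(e+1)$-dimensional span of $v(\zeta)$ and its first derivatives. Consider the $\mathbb K$-span of the columns attached to the tile at the origin. By $(*)$ it contains $A_{\sigma}\otimes v(\zeta_{c,j})$ for all $\sigma,c,j$. It also contains $A_\sigma\otimes T(\zeta_{c,j})$ whenever $\sigma\in c$.

The spaces $T(\zeta)$ are tangent spaces to the cone over a Segre–Veronese variety. They are translates of one another under the irreducible action of $GL_2^e$ on $\mathbb F^Q$. Moreover,
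$$J=\frac{M^e}{e+4}\le\frac{M^e}{e+1}-(e+1).$$
By Lemma 2, for fixed $c$ the spaces $T(\zeta_{c,j})$ span a space of dimension $(e+1)J=M^e-3J$. The vectors $v(\zeta)$ span $\mathbb F^Q$, so the $3J$ generic vectors $v(\zeta_{c',j})$ with $c'\neq c$ fill the remaining dimensions.

The $\mathbb K$-span therefore contains $A_\sigma\otimes\mathbb F^Q$ for every $\sigma$, and has dimension $8M^e=|B|$. Tiles with different $b$ give disjoint supports, so (2) follows. ∎

### 3.2 From the model to monomials

For a finite set $\Gamma\subset\mathbb N^d$, let $E_\Gamma$ be the span of the monomials $x^\alpha$ with $\alpha\in\Gamma$. Let $\partial\Gamma$ be the set of points of $\Gamma$ within sup-distance $M$ of $\mathbb Z^d\setminus\Gamma$.

**Proposition 4.** $Z(E_\Gamma)\le\kappa_d|\Gamma|+C_d|\partial\Gamma|$.

*Proof.* Call a tile $B$ *good* if all its translates $B+(\sigma,0)$ lie in $\Gamma$. The union of these translates has diameter at most $M$. So $B$ is good as soon as one of them meets $\Gamma\setminus\partial\Gamma$.

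Keep the model nodes attached to good tiles. There are at most $\kappa_d|\Gamma|$ of them. By Lemma 3, their sum is supported in $\partial\Gamma$, and their columns span a subspace of $\mathbb F^\Gamma$ of codimension at most $|\partial\Gamma|$.

For any cell $P$, the vectors $(z^\alpha)_{\alpha\in P}$ span $\mathbb F^P$. So any function supported at one point is the sum of the values of at most $|P|$ model nodes. Thus $O(|\partial\Gamma|)$ further nodes make the sum zero. At most $|\partial\Gamma|$ more nodes, of weight zero, make the columns restricted to $\Gamma$ span $\mathbb F^\Gamma$. We have found a regular zero of the map
$$F_0(w,z)=\Big(\sum_jw_jz_j^\alpha1_{P_j}(\alpha)\Big)_{\alpha\in\Gamma}.$$

We lift this zero by a degeneration in the style of Viro's patchworking and Draisma's tropical method [Dr]. Let $h(\alpha)=\sum_ih_i(\alpha_i)$. For $i\le s$ take $h_i(a)=a^2$. For $i>s$ take $h_i$ convex and piecewise linear, with break points exactly at $M\mathbb Z-\frac12$. For each cell $P_j$ there is then an affine function $\ell_j(\alpha)=u_j\cdot\alpha+c_j$ such that $h\ge\ell_j$ on $\mathbb Z^d$, with equality exactly on $P_j$.

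For $\tau>0$, take the rule with nodes $x_j=(\tau^{-u_{ji}}z_{ji})_{i\le d}$ and weights $\tau^{-c_j}w_j$. Its value on $x^\alpha$, multiplied by $\tau^{h(\alpha)}$, is
$$F_\tau(w,z)_\alpha=\sum_j\tau^{h(\alpha)-\ell_j(\alpha)}w_jz_j^\alpha.$$
As $\tau\to0$, we have $F_\tau\to F_0$ locally in $C^1$. So $F_\tau$ has a regular zero for small $\tau$. Since $F_\tau$ differs from $\Phi$ only by invertible scalings, this is a regular null rule for $E_\Gamma$. ∎

### 3.3 From monomials to general spaces

**Proposition 5.** *Let $E$ be a finite-dimensional space of analytic functions on a connected open set $U\subset\mathbb F^d$. Suppose that no nonzero $f\in E$ vanishes at any point to order greater than $k$, where $k\ge1$. Then, with nodes in $U$,*
$$Z(E)\le\kappa_d\dim E+C_d'k^{d-1}.$$

*Proof.* Let $\mathbf f$ be a vector whose entries form a basis of $E$. Choose rationally independent $\omega_1,\dots,\omega_d\in[1,2]$, and order $\mathbb N^d$ by the weight $\omega\cdot\alpha$. Let $\Gamma$ be the set of $\alpha$ for which $\partial^\alpha\mathbf f$ is not a combination of earlier derivatives, with quotients of analytic functions as coefficients.

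The derivatives of $\mathbf f$ at any point have full rank, so $|\Gamma|=\dim E$. Differentiating a relation shows that the complement of $\Gamma$ is stable under adding unit vectors. Thus $\Gamma$ is downward closed.

Choose $p\in U$ at which $\det(\partial^\alpha\mathbf f)_{\alpha\in\Gamma}\ne0$. By Cramer's rule, the coefficients in the relations above are analytic at $p$. The basis of $E$ dual to the Taylor coefficients indexed by $\Gamma$ therefore satisfies
$$f_\alpha(p+x)=x^\alpha+\text{terms of higher weight}.$$
It follows that
$$\tau^{-\omega\cdot\alpha}f_\alpha\big(p+(\tau^{\omega_i}x_i)_i\big)\longrightarrow x^\alpha$$
locally in $C^1$ as $\tau\to0$. A regular null rule for $E_\Gamma$ persists, so $Z(E)\le Z(E_\Gamma)$.

Some monomial of degree at most $k$ occurs in $f_\alpha$, so $|\alpha|\le\omega\cdot\alpha\le2k$. If $\alpha\in\partial\Gamma$, then either some $\alpha_i<M$ or $\alpha+(M,\dots,M)\notin\Gamma$. Each line in the direction $(1,\dots,1)$ contains at most $2M$ such points, and only $O(k^{d-1})$ of these lines meet $\Gamma$. Now apply Proposition 4. ∎

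*Proof of Theorem 1.* Proposition 5 and Lemma 1 give the upper bound for $\Pi_k^d$, with nodes in any prescribed ball.

For a variety $X$, use an analytic chart in its smooth locus. A nonzero $f\in E_k$ vanishes at a point of the chart to order at most $k\deg X$. To see this, restrict $f$ to a general linear curve section through the point and apply Bézout's theorem. So Proposition 5 applies again.

For $d\ge3$, the lower bound is the parameter count. For $d=1,2$, it follows from [CCG]: the monomial $xy^{k-1}$ has complex rank $k$, and $xy^az^b$ with $a,b\ge1$ has complex rank $(a+1)(b+1)$. Real rank is at least complex rank. ∎

## 4. Proof of Theorem 2

Suppose we have a null rule for $\Pi^m_k$, where $m<d$, with $N$ nodes and nonzero weights. Let $h$ be the rank of the evaluations at its nodes on $\Pi^m_{k-1}$.

Regard it as a null rule for $\Pi_k^d$ supported in $\mathbb F^m\times\{0\}$, and let $T$ be the image of $d\Phi$. Testing the derivatives $\partial_i$ with $i>m$ on $x_i\Pi^m_{k-1}$ gives
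$$(d-m)h\le\dim T\le(d+1)N.$$

The group $GL_{d+1}$ acts irreducibly on $(\Pi_k^d)^*\cong\operatorname{Sym}^k\mathbb F^{d+1}$, moving nodes by projective transformations. A generic $g$ keeps our nodes in $\mathbb F^d$. It carries our rule to a null rule whose differential has image $gT$. By Lemma 2, the union of at most $D/\dim T+\dim T$ such rules is regular. Hence
$$\frac{(d+1)R(d,k)}{D}\le\frac Nh\cdot\frac{d+1}{d-m}+\frac{N^2(d+1)^2}{D}.\tag2$$

By (1), it suffices to show that the left side has upper limit at most $1$. Passing to subsequences leaves three cases.

*Case 1: $d$ is constant.* This is Theorem 1.

*Case 2: both $d$ and $k$ tend to infinity.* Take $m=1$ and the divided difference at $k+2$ points. Then $N=k+2$ and $h=k$. Eventually $D\ge\max(d,k)^5/120$, so the right side of (2) tends to $1$.

*Case 3: $k\ge3$ is constant.* We use the theorem of Berens, Schmid and Xu ([BSX]; see [vDE, Proposition 4.2 and Remark 4.1]). For each $m$ there is a positive measure with a density on $\mathbb R^m$ that has, for every $j$, a positive rule $\mathcal G_j$ of degree $2j+1$ with $\binom{m+j}{m}$ nodes.

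Put $j=\lfloor k/2\rfloor$. Then $\mathcal G_{j+1}-\mathcal G_j$ is null on $\Pi_k^m$. A real polynomial of degree at most $j+1$ that vanishes at the nodes of $\mathcal G_{j+1}$ is zero, because its square has integral zero. Since $j+1\le k-1$, we get $h\ge\binom{m+j+1}{m}$. Therefore
$$\frac Nh\le1+\frac{j+1}{m+j+1}.$$
In (2), first let $d\to\infty$ and then let $m\to\infty$. ∎

## 5. Periodic positive rules

From now on $\mathbb F=\mathbb R$. Let $\Omega\subset\mathbb R^d$ be bounded, open, convex and symmetric about $0$.

We say that $\Omega$ *admits density $\rho$* if the following holds for every compact $\Omega'\subset\Omega$ and every $\varepsilon>0$. There is a periodic set $X\subset\mathbb R^d$ with at most $(\rho+\varepsilon)|\Omega|/(2\pi)^d$ points per unit volume, carrying periodic weights $\lambda_x>0$, such that
$$\sum_{x\in X}\lambda_xF(x)=\int F,\qquad\|F\|_2^2\le C\sum_{x\in X}\big(|F(x)|^2+|\nabla F(x)|^2\big)\tag3$$
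for all Schwartz functions $F$ with $\operatorname{supp}\widehat F\subset\Omega'$. This property is invariant under linear changes of variables.

Given a lattice $L$ and a positive integer $q$, put $\Gamma_q=\Omega\cap q^{-1}L$. Let $V_q$ be the space of real trigonometric polynomials with frequencies in $\Gamma_q$. We regard them as functions on the torus $\mathbb T_q=\mathbb R^d/\Lambda_q$, where
$$\Lambda_q=\{x:\ x\cdot\gamma\in2\pi\mathbb Z\text{ for all }\gamma\in q^{-1}L\}.$$
A rule on $\mathbb T_q$ is *exact* if it gives the mean value on $V_q$.

**Lemma 6.** *If $V_q$ has exact regular positive rules with at most $(\rho+o(1))|\Gamma_q|$ nodes as $q\to\infty$, then $\Omega$ admits density $\rho$.*

*Proof.* Let $\Theta\ni0$ be a fundamental parallelepiped of $q^{-1}L$, with $q$ so large that $\Omega'-\Theta\subset\Omega$. Let $X$ be the preimage in $\mathbb R^d$ of the nodes $x_j$, with weights $w_j\operatorname{vol}\mathbb T_q$. For large $q$ its density is as required.

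For $\theta\in\Theta$, set
$$F_\theta(x)=\sum_{n\in\Lambda_q}F(x+n)e^{-i\theta\cdot(x+n)}.$$
The Fourier coefficients of $F_\theta$ are proportional to $\widehat F(\gamma+\theta)$, so $F_\theta\in V_q\otimes\mathbb C$. Exactness for $F_0$ gives the identity in (3). Regularity gives, uniformly in $\theta$,
$$\|F_\theta\|^2_{L^2(\mathbb T_q)}\le C\sum_j\big(|F_\theta(x_j)|^2+|(\nabla+i\theta)F_\theta(x_j)|^2\big).$$
Integrating over $\Theta$ and applying Parseval's identity gives the inequality in (3). ∎

**Lemma 7.** *Suppose an exact positive rule on $\mathbb T_q$ has $N$ nodes, and the image of $d\Phi$ has codimension $r$. Then there is an exact regular positive rule with at most $N+r+1$ nodes.*

*Proof.* Assume $r\ge1$. Let $E\subset V_q$ be the $r$-dimensional space of functions with double zeros at all the nodes. These functions have mean zero, so no nonzero one is nonnegative. Hence $0$ is interior to the convex hull of the evaluations $\delta_y$ in $E^*$.

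Choose finitely many $y$ for which this remains true. Perturb them so that any $r$ of the evaluations are independent, which is possible by analyticity. Carathéodory's theorem then gives $y_0,\dots,y_r$ and $c_i>0$ such that $\sum c_i\delta_{y_i}=0$ on $E$ and the $\delta_{y_i}$ span $E^*$.

Adjoin the $y_i$ with weight zero. The enlarged rule is exact and regular, so the exact rules near it form a manifold. The functional $\sum c_i\delta_{y_i}$ annihilates $E$, so it lies in the image of the original $d\Phi$. The manifold therefore has a tangent vector whose components in the new weights are the $c_i$. Moving slightly along a curve with this tangent vector makes all weights positive and preserves regularity. ∎

**Proposition 8.** *The square admits density $1/3$, and the disc admits density $\rho_*$.*

*Proof.* Suppose $L\cap\Omega=\{0\}$. The subgroup of $\mathbb T_q$ annihilating $L$ has $q^2$ points, and equal weights on it give an exact rule. A function $\sum c_\gamma e^{i\gamma\cdot x}$ has double zeros on this subgroup exactly when
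$$\sum_{\gamma\in S\cap\Omega}c_\gamma(1,\gamma)=0$$
for each coset $S$ of $L$ in $q^{-1}L$. If no set $S\cap\Omega$ contains three collinear points, the codimension in Lemma 7 is therefore
$$r=\sum_S(|S\cap\Omega|-3)_+.$$

*The square.* For $\Omega=(-1,1)^2$, let $L$ be generated by $(2,0)$ and $(1,2/3)$. Then $L\cap\Omega=\{0\}$. A coset meets $\Omega$ in at most three consecutive rows, with at most one point in each. If there are three points, their abscissae are $x,x\pm1,x$, so they are not collinear. Thus $r=0$. Since $L$ has covolume $4/3$, we have $q^2\sim|\Gamma_q|/3$. Apply Lemma 6.

*The disc.* For the unit disc, let $L$ be the hexagonal lattice with minimal distance $a=3/\sqrt7>1$. Its only nonzero distances below $2$ are $a$ and $\sqrt3a$. In particular, no set $S\cap\Omega$ contains three collinear points.

Delete from $S\cap\Omega$ one point of each pair at distance $\sqrt3a$. The remaining points are pairwise at distance $a$, so there are at most three. Hence $r$ is at most the total number of such pairs.

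Write $\sqrt3a=2\cos\varphi$, so that $\sin\varphi=1/\sqrt{28}$. Up to sign, $L$ has three vectors of length $\sqrt3a$. Two unit discs whose centres are at this distance intersect in area $2\varphi-\sin2\varphi$. The covolume of $L$ is $9\sqrt3/14=3\sin2\varphi$. Therefore
$$\frac{q^2+r+1}{|\Gamma_q|}\le\frac{3\sin2\varphi+3(2\varphi-\sin2\varphi)}{\pi}+o(1)=\rho_*+o(1).$$
Apply Lemmas 7 and 6. ∎

**Proposition 9.** *The cube $(-1,1)^d$ admits density $1/(d+1)$ for every $d\ge3$.*

*Proof.* Take $L=\mathbb Z^d$ and rescale the torus to $(\mathbb R/2\pi\mathbb Z)^d$. Then $V_q$ becomes the space $V^{(d)}$ of trigonometric polynomials of degree less than $q$ in each variable. Put $n=2q-1$, so that $\dim V^{(d)}=n^d$. By induction on $d$, we construct exact regular positive rules with $n^d/(d+1)+O(n^{d-1})$ nodes. Lemma 6 then gives the claim.

*Base case $d=3$.* Take equal weights on the grid $(2\pi/q)\mathbb Z^3$ and on its translate by $(\pi/q)(1,1,1)$. This rule is exact and has $2q^3$ nodes.

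Suppose $f$ has double zeros at all nodes. Since the node set is invariant under the grid, so does the component of $f$ with frequencies in any one class modulo $q$. That component is an exponential times a multiaffine polynomial $p$ in the variables $z_j=e^{-iqx_j}$, and $p$ has double zeros at $\pm(1,1,1)$.

Expand $p$ in the basis $\prod_j(1\pm z_j)$. One double zero kills the coefficients with at most one minus sign. The other kills those with at most one plus sign. So $p=0$, and the rule is regular.

*Inductive step.* Let $e=d-1\ge3$, and let $H$ be the node set of the rule for $V^{(e)}$. We first construct an exact regular positive rule for $V^{(e)}$ whose node set $Y=Y_0\sqcup Y_1$ has $2n^e/(d+1)+O(n^{e-1})$ points and satisfies:

$(**)$ For $i=0$ and for $i=1$, no nonzero $f\in V^{(e)}$ has both $f=0$ on $Y$ and $\nabla f=0$ on $Y_i$.

The $d|H|$ value and derivative functionals at $H$ span the dual of $V^{(e)}$. Their space of relations therefore has dimension $O(n^{e-1})$, and the same bound holds for any subfamily. Split $H$ into halves $H_0$ and $H_1$, up to rounding. Let $E_i$ consist of the $f$ with $f=0$ on $H$ and $\nabla f=0$ on $H_i$. Then
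$$\dim E_i\le n^e-\tfrac{d+1}2|H|+O(n^{e-1}).$$

Nonzero elements of $V^{(e)}$ vanish to order at most $en$. By Proposition 5, double zeros at some $\dim E_i/d+O(n^{e-1})$ points force an element of $E_i$ to vanish. These conditions also have only $O(n^{e-1})$ relations. So for every $l$, double zeros at $l$ generic points cut $E_i$ down to dimension at most $(\dim E_i-dl)_++O(n^{e-1})$.

Take
$$l=\Big\lceil\frac{n^e}{d+1}-\frac{|H|}2+Cn^{e-1}\Big\rceil$$
with $C$ large. The remaining dimension is then at most $l$, so simple zeros at $l$ further generic points reduce it to zero. Adding $l$ generic points to each $H_i$ thus gives sets $Y_i$ satisfying $(**)$.

Give the new points small positive weights. Since $H$ is regular, a small change of its nodes and weights restores exactness. Positivity, regularity and $(**)$ are open conditions, so they are preserved.

Now take the nodes $(\theta_y+2\pi j/q,\ y)$, for $y\in Y$ and $0\le j<q$, with weights $w_y/q$. For any offsets $\theta_y$ this rule is exact on $V^{(d)}$. It has $q|Y|=n^d/(d+1)+O(n^{d-1})$ nodes.

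To prove regularity, split a function with double zeros at these nodes according to its first frequency modulo $q$. The component of class $0$ vanishes because $Y$ is regular. Every other component has the form
$$e^{ir\theta}\big(f_0(y)+e^{-iq\theta}f_1(y)\big),\qquad f_0,f_1\in V^{(e)}\otimes\mathbb C.$$
With $z_y=e^{-iq\theta_y}$, its double zeros say
$$f_0(y)=f_1(y)=0,\qquad\nabla f_0(y)+z_y\nabla f_1(y)=0\qquad(y\in Y).$$
This system makes sense for $(z_y)\in(\mathbb{CP}^1)^Y$. By $(**)$, it has only the zero solution when $z_y=0$ on $Y_0$ and $z_y=\infty$ on $Y_1$. The same is then true on a nonempty Zariski open set. Such a set contains points with all $|z_y|=1$, and the corresponding offsets make the rule regular. ∎

## 6. Proof of Theorem 3

### Reduction to a torus or a sphere

In each case, $E_k$ is the space of $G$-invariant polynomials on a closed manifold $\mathcal M$, where $G$ is a finite reflection group.

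For the first three rows, put $x_i=\cos\theta_i$ and $\mathcal M=(\mathbb R/2\pi\mathbb Z)^d$. The group $G$ consists of sign changes, or of signed permutations in the third row. The frequencies lie in $k\overline\Omega$. Here $\Omega$ is the square $|\xi_1|+|\xi_2|<1$ in the first row, and the cube $(-1,1)^d$ in the next two.

For the last row, $\mathcal M=S^2$ and $\Omega$ is the unit disc. For the sphere, $G$ is trivial. For the disc, $G$ is generated by $x_3\mapsto-x_3$. For the triangle, $G$ consists of all sign changes, the $x_i^2$ are barycentric coordinates, and we rename the spherical degree $2k$ as $k$.

In every case $\Omega$ admits density $\rho$, by §5, and
$$\dim E_k\sim\frac{k^d\,|\Omega|\operatorname{vol}\mathcal M}{(2\pi)^d\,|G|}.\tag4$$

The weighted measure lifts to $\mathcal M$ with an invariant integrable density $W$, smooth away from the mirrors of $G$. Admissibility gives $W\ge g$, where $g$ is a positive constant times an even power of the product of the mirror equations. These equations are $\sin\theta_i$, $\cos\theta_i-\cos\theta_j$ or $x_i$, as appropriate.

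By Bernstein's inequality, $|f|\ge\|f\|_\infty/2$ on some ball of radius $c/k$, for each $f\in E_k$. Since $g$ has bounded order of vanishing, it follows that for large $k$
$$\|f\|_\infty\le k^C\|gf\|_2\qquad(f\in E_k).\tag5$$

Fix a small $\delta>0$. We construct rules with $(\rho+O(\delta))\dim E_k$ nodes for all large $k$. We write $O(k^{-\infty})$ for a quantity that decays faster than every power of $k$.

### Step 1: Near the mirrors

Choose a smooth invariant function $0\le\psi\le1$ that vanishes near the mirrors and equals $1$ outside their $\delta$-neighbourhood. Put $W_1=\psi W+(1-\psi)g$. Then $W_1$ is smooth and $g\le W_1\le W$.

Split the measure with density $W-W_1$ into $O(\delta^{1-d})$ positive pieces, each supported in a cube of side $O(\delta)$ in angular coordinates. On the sphere, use rotated latitude and longitude. In these coordinates, Bernstein's inequality gives $|\partial^\beta f|\le k^{|\beta|}\|f\|_\infty$. For a suitable $C$ independent of $\delta$, the Taylor polynomial of degree $m=\lceil C\delta k\rceil$ therefore approximates $f$ on the cube within $2^{-m}\|f\|_\infty$.

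By Tchakaloff's theorem [T], each piece has a positive rule of degree $m$ with at most $\binom{m+d}d$ nodes in its cube. Together these rules have $O(\delta k^d)$ nodes. They integrate $f$ against $W-W_1$ with error $O(k^{-\infty})\|f\|_\infty$.

### Step 2: Transplanting the periodic rule

Cut a fundamental domain of $G$ into small pieces, and enlarge them slightly to coordinate patches $U_a$ with boundaries of measure zero. On the sphere, the coordinates are orthogonal projections to tangent planes, and each $U_a$ lies in the disc of radius $\delta$ about the origin. We can arrange that
$$\sum_a|U_a|\le(1+\delta)\operatorname{vol}\mathcal M/|G|.$$

Choose smooth $\chi_a\ge0$, compactly supported in $U_a$, with $\sum_a\sum_{\sigma\in G}\chi_a\circ\sigma=1$. Let $J_a$ be the Jacobian of the chart, and set
$$F_af=|G|\,\chi_aW_1J_a\,f\in C_c^\infty(\mathbb R^d).$$
For $f\in E_k$, invariance gives
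$$\sum_a\int F_af=\int_{\mathcal M}fW_1,\qquad\sum_a\|F_af\|_2\ge c\|gf\|_2.\tag6$$

We claim that for every $j$,
$$|\widehat{F_af}(\xi)|\le C_j|\xi|^{-j}\|f\|_\infty\qquad\text{when }\xi\notin(1+\delta)k\Omega.\tag7$$
On the torus, expand $f$ into its $O(k^d)$ exponentials. Each frequency $\gamma$ satisfies $|\xi-\gamma|\ge c|\xi|$, and (7) follows.

On the sphere, rotate so that $\xi=(|\xi|,0)$. For fixed $x_2$, write $(x_1,x_3)=r(\sin\theta,\cos\theta)$. Then $f=\sum_{|l|\le k}c_l(x_2)e^{il\theta}$, with $|c_l|\le\|f\|_\infty$. The derivative of the phase $l\theta-|\xi|r\sin\theta$ has modulus at least
$$|\xi|\sqrt{1-\delta^2}-k\ge c|\xi|,$$
and its higher derivatives are $O(|\xi|)$. Repeated integration by parts in $\theta$ proves (7).

The same estimate holds for $x^\beta F_af$. So $F_af$ differs from a function with spectrum in $(1+2\delta)k\overline\Omega$ by $O(k^{-\infty})\|f\|_\infty$ in every Schwartz seminorm.

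Take a periodic rule satisfying (3), with $\varepsilon=\delta$ and $\Omega'=\frac{1+2\delta}{1+3\delta}\overline\Omega$. Contract it by the factor $(1+3\delta)k$. The resulting weights satisfy $\lambda_x\asymp k^{-d}$. Let $X_a$ be the set of its nodes in $U_a$. By (4),
$$\sum_a|X_a|\le(\rho+O(\delta))\dim E_k.$$

For $b_{a,x}\in\mathbb R$ and $v_{a,x}\in\mathbb R^d$, define $\Psi(b,v)\in E_k^*$ by
$$\Psi(b,v)f=\sum_a\sum_{x\in X_a}\lambda_x(1+b_{a,x})\,(F_af)(x+v_{a,x}).$$
When all $|b_{a,x}|<1$, this is a rule with nonnegative weights. From (3), (5) and (6) we obtain, for large $k$,
$$\Psi(0)f=\int_{\mathcal M}fW_1+O(k^{-\infty})\|f\|_\infty,\qquad\|d\Psi(0)^*f\|\ge k^{-C}\|f\|_\infty.\tag8$$

### Step 3: Exactness

Give $E_k$ the $L^2$ norm, which is equivalent to the sup norm up to a power of $k$. By (8), $d\Psi(0)$ has a right inverse $A$ of norm at most $k^{C}$, after enlarging $C$. By Bernstein's inequality, the second derivative of $\Psi$ on the unit ball also has norm at most $k^C$.

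Let $\eta\in E_k^*$ be integration against $W$, minus $\Psi(0)$, minus the rule of Step 1. Then $\|\eta\|=O(k^{-\infty})$. For large $k$, the map
$$y\longmapsto\eta-\big(\Psi(Ay)-\Psi(0)-y\big)$$
is a contraction of the ball $\|y\|\le2\|\eta\|$. Its fixed point satisfies $\Psi(Ay)=\Psi(0)+\eta$ and $\|Ay\|<1$.

The rule $\Psi(Ay)$, together with the rule of Step 1, is therefore exact on $E_k$. It has nonnegative weights and at most $(\rho+O(\delta))\dim E_k$ nodes. Discard the nodes of weight zero and project the rest to the domain. Since $\delta$ was arbitrary, Theorem 3 follows. ∎

## 7. What remains open

These results are asymptotic existence theorems. They do not give the exact value of $r_{\max}$, and Theorems 1 and 2 give no useful control of the size of the weights. On the sphere, a gap remains between $\rho_*$ and the value $1/3$ suggested by McLaren's efficiency count [M]. Theorem 3 also does not cover total degree on the cube or simplex for $d\ge3$.

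## References

[AH] J. Alexander, A. Hirschowitz, Polynomial interpolation in several variables, *J. Algebraic Geom.* 4 (1995).

[BC] A. Taveira Blomenhofer, A. Casarotti, Nondefectivity of invariant secant varieties, arXiv:2312.12335.

[BHMT] J. Buczyński, K. Han, M. Mella, Z. Teitler, On the locus of points of high rank, *Eur. J. Math.* 4 (2018).

[BM] J. Buczyński, M. Michałek, The asymptotics of maximal rank of three-way tensors, arXiv:2611.34052.

[BSX] H. Berens, H. J. Schmid, Y. Xu, Multivariate Gaussian cubature formulae, *Arch. Math.* 64 (1995).

[BT] G. Blekherman, Z. Teitler, On maximum, typical and generic ranks, *Math. Ann.* 362 (2015).

[CCG] E. Carlini, M. V. Catalisano, A. V. Geramita, The solution to the Waring problem for monomials and the sum of coprime monomials, *J. Algebra* 370 (2012).

[CY] Z. Cheng, D. Yu, Positive cubature on $S^2$: low-degree rigidity and uniform bounds, arXiv:2609.40210.

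[dDK] P. J. di Dio, M. Kummer, The multidimensional truncated moment problem: Carathéodory numbers from Hilbert functions, *Math. Ann.* 380 (2021).

[DP] A. De Paris, The asymptotic leading term for maximum rank of ternary forms of a given degree, arXiv:1510.08048.

[Dr] J. Draisma, A tropical approach to secant dimensions, *J. Pure Appl. Algebra* 212 (2008).

[H] X. Huang, Polynomial spaces are locally Paley–Wiener: spectral geometry and sampling redundancy, arXiv:2611.25844.

[M] A. D. McLaren, Optimal numerical integration on a sphere, *Math. Comp.* 17 (1963).

[RS] C. Riener, M. Schweighofer, Optimization approaches to quadrature, *J. Complexity* 45 (2018).

[T] V. Tchakaloff, Formules de cubatures mécaniques à coefficients non négatifs, *Bull. Sci. Math.* 81 (1957). For general measures see C. Bayer, J. Teichmann, The proof of Tchakaloff's theorem, *Proc. Amer. Math. Soc.* 134 (2006).

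[vDE] J. F. van Diejen, E. Emsiz, Exact cubature rules for symmetric functions, *Math. Comp.* 88 (2019).
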